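\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\cat}[1]{\ensuremath{\operatorname{CAT}(#1)}}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\diam}{diam}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title{Artin groups satisfy the uniform power alternative}
\author{Claude}
\date{Autonomous unpublished manuscript}

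\begin{abstract}
We prove that for every finitely generated Artin group there is an integer $N$ such that the $N$-th powers of any two elements commute or generate a free group of rank two. The proof rests on a combination theorem for actions on \cat{-1} spaces. We apply it to Artin complexes with deformed dihedral angles, and to branched covers of the complex hyperbolic structures of Couwenberg, Heckman and Looijenga. The local hypotheses are verified by shrinking the links of these spaces to a point without ever increasing lengths.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
A group satisfies the \emph{power alternative} if for any two elements $g,h$ there is $n\ge1$ such that $g^n$ and $h^n$ commute or generate a free group of rank two. The alternative is \emph{uniform} if one $n$ serves for all pairs. It goes back to a question of Wise \cite[Question~2.7]{Bes}, and Martin asked which Artin groups satisfy it \cite[Question~1.2]{Mar}.

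It is known for right-angled Artin groups \cite{Bau}, for those Artin groups that embed in mapping class groups \cite{Kob}, for even Artin groups of FC type \cite{AF}, and for two-dimensional Artin groups of hyperbolic type \cite{Mar}. Oh and Park recently proved it for a class of hierarchically hyperbolic groups \cite{OP}.

The closest work to ours is that of Hagen, Martin and Sartori \cite{HMS}. They prove a combination theorem for actions on trees, and deduce that the alternative passes from the factors of a visual splitting to the whole Artin group, provided that two conjectures on parabolic subgroups hold. They also prove the uniform alternative for $(2,2)$-free triangle-free Artin groups. One of the two conjectures has since been proved in a preprint of OpenAI \cite{OAI}. Visual splittings, however, say nothing about Artin groups with no infinite label, such as those of types $E_8$ and $\widetilde E_8$.

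\subsection{The uniform power alternative for Artin groups}
We answer Martin's question completely.

\begin{thmintro}\label{thm:A}
Every finitely generated Artin group satisfies the uniform power alternative.
\end{thmintro}

Thus the conclusion of \cite[Corollary~B]{HMS} holds with no hypothesis, and in uniform form. In contrast with \cite[Theorem~C]{HMS}, our exponent is not explicit.

\subsection{A combination theorem}
We replace trees by \cat{-1} spaces. The following property of elliptic isometries of trees then becomes a hypothesis. An isometry $u$ of a \cat0 space is a \emph{half-turn} if it fixes the midpoint of $[x,ux]$ for every $x$. In a \cat1 space we require this only when $d(x,ux)<\pi$. A half-turn may have infinite order.

\begin{thmintro}[power alternative for actions on \cat{-1} spaces]\label{thm:B}
Let $G$ act by isometries on a complete \cat{-1} space $Z$. Fix an invariant family, possibly empty, of closed convex subsets at pairwise distance at least $1$, called \emph{cusps}. Suppose that there are $N\ge1$ and $0<\epsilon<1$ such that:
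\begin{enumerate}[\rm(C1)]
\item the stabilisers of points, of axes of loxodromic elements, and of cusps satisfy the power alternative with exponent $N$;
\item if $g$ is elliptic, then $\Fix(g^k)=\Fix(g)$ for $k\ne0$, and $g^k$ is a half-turn for $|k|\ge N$;
\item a strictly decreasing chain of non-empty fixed-point sets of subgroups has at most $N$ terms;
\item if $x$ lies in no cusp, the elements moving $x$ by less than $\epsilon$ have a common fixed point;
\item no loxodromic element preserves a cusp, and for every $D$ there is $n$ such that $d(x,g^kx)\ge D$ whenever $g$ is a non-elliptic element preserving a cusp, $x$ is in the frontier of that cusp, and $|k|\ge n$.
\end{enumerate}
Then $G$ satisfies the uniform power alternative.
\end{thmintro}

Condition (C3) plays the role of the stabilisation property of \cite{HMS}.

\subsection{Negatively curved spaces for Artin groups}
In indefinite type we apply Theorem~\ref{thm:B} to the Artin complex, built from hyperbolic simplices. In spherical type, and in types $\widetilde D_n$ and $\widetilde E_n$, we use the complex hyperbolic structures on mirror complements constructed in \cite{CHL,HL}. The other affine Artin groups embed in these.

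Most of the work concerns the tangent cones of these spaces. Theorem~\ref{thm:good} says that they are \cat0 and that large powers act on them by half-turns. The first assertion contains the conjectures of Charney--Davis \cite{CD} and, for Coxeter groups, of Allcock \cite{All}; see \cite{PP} for complex dimension two. We know of no published proof, so we prove everything that we need. The idea is to deform each link to a point without increasing lengths, which an inequality for Dunkl metrics (Lemma~\ref{lem:ineq}) makes possible. We do not use \cite{OAI}, whose intersection theorem reappears along the way.

\subsection{Organisation of this paper}
Section~\ref{sec:prelim} collects preliminaries, and Section~\ref{sec:comb} proves Theorem~\ref{thm:B}. Section~\ref{sec:cones} introduces the cones and the spaces modelled on them. Section~\ref{sec:shrink} proves Theorem~\ref{thm:good}. Section~\ref{sec:affine} treats affine types. Section~\ref{sec:end} proves Theorem~\ref{thm:A} and ends with a question.

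\section{Preliminaries}\label{sec:prelim}

The uniform power alternative passes to subgroups, finite-index overgroups and finite direct products, with controlled exponents \cite[Section~2]{HMS}. Any multiple of an exponent is an exponent. Our reference for \cat\kappa\ geometry is \cite{BH}.

Let $A_S$ and $W_S$ be the Artin and Coxeter groups of a Coxeter matrix $(m_{ij})$ on a finite set $S$. A \emph{parabolic} subgroup is a conjugate of a subgroup $A_T$, $T\subseteq S$. Let $B$ be the matrix with zero diagonal and off-diagonal entries $\cos(\pi/m_{ij})$. For $S$ irreducible with $|S|\ge2$, let $1/t_S$ be the largest eigenvalue of $B$. Then $S$ is \emph{spherical}, \emph{affine} or \emph{indefinite} according as $t_S>1$, $t_S=1$ or $t_S<1$. By the Perron--Frobenius theorem, the proper principal submatrices of $I-t_SB$ are positive definite.

\begin{thm}\label{thm:parab}\leavevmode
\begin{enumerate}[\rm(1)]
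\item \cite{BP} A parabolic subgroup of $A_S$ contained in $A_T$ is parabolic in $A_T$. In particular, strict chains of parabolic subgroups have at most $|S|+1$ terms.
\item \cite{CGGW} If $W_S$ is finite, intersections of parabolic subgroups are parabolic, and parabolic subgroups are closed under taking roots.
\item \cite{CP,BP} For $T\subseteq S$, the following rule defines a map of sets $r\colon A_S\to A_T$. Given a word $s_1^{e_1}\cdots s_m^{e_m}$ with $e_i=\pm1$, let $w_i$ be the shortest element of $W_Ts_1\cdots s_i$. Replace the $i$-th letter by $t^{e_i}$ if $w_{i-1}s_iw_{i-1}^{-1}=t\in T$, and delete it otherwise.
\end{enumerate}
\end{thm}

\begin{lem}\label{lem:inner}
If $z\in A_S$ normalises $A_T$, then $z^{|T|!}$ acts on $A_T$ by an inner automorphism.
\end{lem}

\begin{proof}
The shortest element $w$ of $W_Tz$ permutes the simple roots of $T$. So for $y=z^{|T|!}$ the shortest element of $W_Ty$ is $w^{|T|!}$, which commutes with $T$. The rule defining $r$ now gives $r(yp)=r(y)p$ and $r(py)=pr(y)$ for $p\in A_T$. Hence $r(y)p=r((ypy^{-1})y)=(ypy^{-1})r(y)$.
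\end{proof}

\section{Groups acting on \cat{-1} spaces and the power alternative}\label{sec:comb}

Assume the hypotheses of Theorem~\ref{thm:B}. Let $\tau(g)=\inf_xd(x,gx)$. If $\tau(g)>0$, then $g$ is loxodromic and has a unique axis. Write $\pi_Y$ for the projection to a closed convex set $Y$. Standard \cat{-1} geometry gives a universal constant $K$ such that:
\begin{enumerate}[\rm(i)]
\item if $d(x,y)\le d(x,Y)+1$, then $d(\pi_Yx,\pi_Yy)\le K$;
\item if $d(Y,Y')\ge1$, then $\diam\pi_Y(Y')\le K$;
\item if $d(\pi_Yx,\pi_Y(Y'))\ge K$, then $d(\pi_{Y'}x,\pi_{Y'}(Y))<K$.
\end{enumerate}
The constants below do not depend on $g$ or $h$.

\begin{lem}\label{lem:axes}
There is $L$ such that, if $g$ is loxodromic with axis $Y$, then $\tau(g)\ge\epsilon$, and $\diam\pi_Y(hY)\le L\tau(g)$ whenever $hY\ne Y$.
\end{lem}

\begin{proof}
By (C5), some $x\in Y$ lies in no cusp, so $\tau(g)\ge\epsilon$ by (C4). Suppose that $\diam\pi_Y(hY)>L\tau(g)$. For $L$ large, a subsegment of $Y$ of length $(N+2)\tau(g)$ lies within $\epsilon/10$ of $hY$. We may assume that it contains $x,gx,\dots,g^{N+1}x$. For the right choice of sign, $u=g^{-1}hg^{\pm1}h^{-1}$ moves each of $x,\dots,g^Nx$ by less than $\epsilon$. By (C4), the sets $F_j=\bigcap_{i=0}^j\Fix(g^{-i}ug^i)$ are non-empty for $j\le N$.

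By (C3) we have $F_j=F_{j+1}$ for some $j<N$, so $gF_j\subseteq F_j$. By (C3) again, $gF_j=F_j$. Hence the closed convex set $F_j$ contains $Y$. So $u$ fixes $Y$ pointwise, $Y$ is the axis of $hgh^{-1}$, and $hY=Y$.
\end{proof}

\begin{lem}[elliptic-elliptic case]\label{lem:ee}
If $g,h$ are elliptic, then they stabilise a common point or cusp, or $\langle g^N,h^N\rangle\cong F_2$.
\end{lem}

\begin{proof}
Let $F=\Fix(g)$ and $F'=\Fix(h)$. If $d(F,F')=0$, then both elements move some point by less than $\epsilon$. If this point lies in a cusp, both preserve that cusp; otherwise (C4) applies.

If $d(F,F')>0$, the distance is realised by a segment $\sigma=[p,p']$ with $p\in F$, as $Z$ is complete and \cat{-1}. For $|k|\ge N$ the midpoint of $[p',g^kp']$ lies in $F$, so $d(p',g^kp')\ge2d(p',p)$ and $\sigma\cup g^k\sigma$ is a geodesic. The same holds for $h^k$. Thus for an alternating product $a_1\cdots a_m$ of non-zero powers of $g^N$ and $h^N$, the segments $\sigma,a_1\sigma,\dots,a_1\cdots a_m\sigma$ concatenate to a geodesic. The product is therefore non-trivial.
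\end{proof}

In the remaining cases we use the conjugates of the element with the larger translation length, an idea that appears in \cite{Fuj}.

\begin{lem}[remaining cases]\label{lem:rest}
There is $n$ such that, if $g$ is not elliptic and $\tau(g)\ge\tau(h)$, then $g,h$ stabilise a common axis or cusp, or $\langle g^n,h\rangle\cong F_2$.
\end{lem}

\begin{proof}
By (C4), a non-elliptic element with $\tau=0$ preserves a cusp. Let $Y$ be the axis of $g$ if $\tau(g)>0$, and a cusp preserved by $g$ otherwise.

Suppose that $h^jY=Y$ for some $j\ne0$. We claim that $hY=Y$. If $h$ is elliptic, then $h^{2j}$ fixes the axis $Y$ pointwise, or fixes a point of the cusp $Y$, and so does $h$ by (C2). If $h$ is not elliptic and $Y$ is an axis, then $Y$ is the axis of $h^j$, hence of $h$. If $h$ is not elliptic and $Y$ is a cusp, then $h$ preserves a cusp $Y'$, and $Y'=Y$ because otherwise $h^j$ would preserve the bounded set $\pi_Y(Y')$. This proves the claim.

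We may thus assume that $h^jY\ne Y$ for all $j\neq0$. Each set $\Pi_j=\pi_Y(h^jY)$, $j\ne0$, has diameter at most $L\tau(g)+K$. Let $\Pi$ be their union. We claim that $\diam\Pi\le L'(\tau(g)+1)$ for a constant $L'$.

If $\tau(h)=0$, fix $J$ and choose $o$ with $d(o,h^jo)\le1$ for $|j|\le J$. By (i), applied to $o$ and $h^j\pi_Yo$, each $\Pi_j$ with $|j|\le J$ comes within $K$ of $\pi_Yo$. As $J$ is arbitrary, the claim follows. If $h$ has an axis $Y'$, choose $o\in Y'$ with $d(o,Y)\le d(Y',Y)+1$. By (i), applied to $h^jo$ and $h^j\pi_Yo$, each $\Pi_j$ comes within $K$ of $\pi_Y(Y')$. Moreover $\diam\pi_Y(Y')\le\diam\Pi_1+\tau(h)+O(1)$, because if a segment $\sigma\subset Y'$ is close to $Y$, then $\sigma\cap h\sigma$ is close to both $Y$ and $hY$. The claim follows again.

By Lemma~\ref{lem:axes} if $Y$ is an axis, and by (C5) if it is a cusp, there is a constant $n$ with $d(\Pi,g^k\Pi)\ge2K$ for $|k|\ge n$. Let $U=\{x:d(\pi_Yx,\Pi)\ge K\}$. Non-zero powers of $g^n$ map $Z\smallsetminus U$ into $U$. By (iii), non-zero powers of $h$ map $U$ into $Z\smallsetminus U$. The ping-pong lemma concludes.
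\end{proof}

Theorem~\ref{thm:B} follows from Lemmas~\ref{lem:ee} and~\ref{lem:rest} and (C1).

\section{Model cones}\label{sec:cones}

\subsection{Real cones}
Let $0<t\le1$ be such that $I-tB$ is positive definite. Let $K^t$ be the Euclidean simplicial cone whose inward unit normals $n_i$, $i\in S$, have Gram matrix $I-tB$. The \emph{real cone} $D_S^t$ is obtained from $A_S\times K^t$ by identifying $(g,x)$ with $(g',x)$ when $g^{-1}g'\in A_T$, where $T=\{i:(n_i,x)=0\}$. The same construction with a simplex in place of $K^t$ gives the \emph{Artin complex}. For $S$ irreducible and not spherical the Artin complex is simply connected, since $A_S$ is then the colimit of the $A_T$, $T\subsetneq S$.

\subsection{Dunkl cones}
Let $W=W_S$ be finite, $V$ its complexified reflection representation and $M\subset V$ the complement of the mirrors $H=\ker\alpha_H$, so that $\pi_1(M/W)=A_S$. Let $P_H$ be the orthogonal projection to $H^\perp$. A \emph{weight} $\kappa$ is a $W$-invariant function on the set of mirrors that is positive or identically zero. The \emph{Dunkl connection}
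\[
\nabla^\kappa=d-\sum_H\kappa_H\frac{d\alpha_H}{\alpha_H}\otimes P_H
\]
on $TM$ is flat and torsion-free. If $W$ is irreducible, then $\sum\kappa_HP_H$ is a scalar $a$. We put $\nu=1-a$, so that the Euler field $E$ satisfies $\nabla^\kappa E=\nu\,\mathrm{id}$. For $\kappa>0$, every proper irreducible parabolic subgroup has a strictly smaller $a$. A weight is \emph{elliptic} if $a<1$ on each irreducible factor.

\begin{thm}[{\cite[Section~3]{CHL}}]\label{thm:CHL}
Let $W$ be irreducible of rank $n\ge2$, and parametrise the non-negative multiples of a positive weight by $\nu\le1$. There are $\nu_*<0$ and a real-analytic family of $W$-invariant parallel Hermitian forms $h=h_\nu$ on $M$, for $\nu_*<\nu\le1$, such that:
\begin{enumerate}[\rm(1)]
\item for $\nu>0$, $h$ is positive definite, and for $0<\nu<1$ every parallel Hermitian form is a multiple of it;
\item for $\nu=0$, $h$ is positive semidefinite with kernel $\C E$;
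\item for $\nu<0$, $h$ has signature $(n-1,1)$ and $h(E,E)<0$.
\end{enumerate}
\end{thm}

In rank one we take $h=|d(z^\nu)|^2$. For $\nu\ne0$, the developing map $\zeta\colon\widetilde M\to\C^n$ can be taken homogeneous of degree $\nu$. The function $\rho=h(\zeta,\zeta)=h(E,E)/\nu^2$ is then a K\"ahler potential for $h$. For $\kappa$ elliptic, the \emph{Dunkl cone} $X_S^\kappa$ is the metric completion of $\widetilde M$, with the product metric if $S$ is reducible. It is a Euclidean cone with radius $\sqrt\rho$.

Real cones and Dunkl cones are the \emph{model cones of type $S$}. For reducible $S$ they are products of model cones. The next lemma is a version, with parameters, of the local product decomposition in \cite[Section~2]{CHL}.

\begin{lem}[normal form]\label{lem:nf}
Let a finite Coxeter group $W$ act on $V_0\oplus V_1\oplus\dots\oplus V_m$, where $V_0$ is fixed and the other $V_j$ are the reflection representations of its irreducible factors. Let $\nabla=d+\Gamma$ be an invariant flat torsion-free connection, defined near $0$ off the mirrors, such that
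\[
\Gamma+\sum_H\frac{d\phi_H\otimes d\phi_H}{\phi_H}\otimes n_H
\]
is holomorphic for some holomorphic defining functions $\phi_H$ of the mirrors and holomorphic vector fields $n_H$. Suppose that $\kappa_H=d\phi_H(n_H)(0)$ is an elliptic weight. Then an equivariant germ of biholomorphism, tangent to the identity, carries $\nabla$ to $\nabla^\kappa$. It depends analytically on parameters if $\nabla$ does.
\end{lem}

\begin{proof}
Let $\mathcal E$ be the radial field. The endomorphism-valued form $\Gamma$ is a sum of homogeneous terms of degree $\ge0$. By invariance, the term $\Gamma_0$ of degree $0$ is that of $\nabla^\kappa$. Also $\Gamma(\mathcal E)$ is holomorphic, with value $-\Lambda=-\sum\kappa_HP_H$ at $0$. The eigenvalues of $\Lambda$ lie in $[0,1)$, so $l-\Lambda$ and $l-\operatorname{ad}\Lambda$ are invertible for all integers $l\ge1$. The Fuchsian equations
\[
\nabla_{\mathcal E}R=0,\quad R(0)=I-\Lambda,\qquad\qquad\nabla_{\mathcal E}Y=R(\mathcal E),\quad Y(0)=0
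\]
therefore have unique holomorphic solutions: an endomorphism $R$, and a vector field $Y$ with linear part $\mathcal E$.

By flatness, $\theta=\nabla R$ satisfies $L_{\mathcal E}\theta+[\Gamma(\mathcal E),\theta]=0$. Its term of degree $0$ is $[\Lambda,\Gamma_0]=0$, so $\theta=0$ by induction on the degree. Likewise $\theta'=\nabla Y-R$ is $\nabla$-closed and vanishes on $\mathcal E$, so $L_{\mathcal E}\theta'+\Gamma(\mathcal E)\theta'=0$ and $\theta'=0$. Thus $\nabla\nabla Y=0$, and the flow of $Y$ preserves $\nabla$.

By Poincar\'e's theorem, a unique germ tangent to the identity takes $Y$ to $\mathcal E$. It is equivariant and depends analytically on parameters. In the new coordinates $\nabla$ is invariant under dilations, so it equals $d+\Gamma_0$.
\end{proof}

Write $(y,z_1,\dots,z_m)$ for these coordinates, and $\nu_j,h_j,E_j,\rho_j$ for the data of $V_j$. For positive weights, the loop $z_j\mapsto e^{i\theta}z_j$ has monodromy $e^{2\pi i\nu_j}\ne1$ on the $j$-th factor and acts trivially on the others. Hence a parallel Hermitian form $h$, and a holomorphic field $E$ with $\nabla E=\nu\,\mathrm{id}$, have the form
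\begin{equation}\label{eq:split}
h=h^0\oplus\bigoplus_jc_jh_j,\qquad E=e+\nu y+\sum_j\frac{\nu}{\nu_j}E_j,
\end{equation}
with $h^0$ a constant form on $V_0$, $c_j\in\R$ and $e\in V_0$.

This applies to $\nabla^\kappa$ near any $p\in V\smallsetminus0$, with the group $W_p$ and with $e=p$; the case $\kappa=0$ follows by continuity. The local fundamental group at $p$ is a retract of $\pi_1M$, as one sees by forgetting the mirrors that miss $p$. So, away from the apex, a Dunkl cone is locally the product of a Euclidean space and a Dunkl cone of smaller rank.

\subsection{Actions modelled on cones}
An isometric action $G\curvearrowright Z$ is \emph{modelled at $x$} on a model cone $C$ of type $T$ if a ball about $x$ is identified with a ball about the apex of some $\R^m\times C$, in such a way that:
\begin{itemize}
\item geodesics from $x$ correspond to rays, and angles at $x$ are preserved;
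\item the stabiliser $G_x$ is identified with a finite-index subgroup of $A_T$, acting on $C$;
\item the ball is disjoint from its translates under $G\smallsetminus G_x$.
\end{itemize}
For example, the action of $A_S$ on the link of the apex of a model cone is cocompact, and is modelled at every point on a cone of smaller rank.

\begin{defi}
A model cone of type $S$ is \emph{good} if:
\begin{enumerate}[\rm(G1)]
\item it is \cat0;
\item intersections of parabolic subgroups of $A_S$ are parabolic, and parabolic subgroups are closed under taking roots;
\item there is $N$ such that $g^k$ is a half-turn for all $g\in A_S$ and $|k|\ge N$.
\end{enumerate}
\end{defi}

\begin{thm}\label{thm:good}
Every model cone is good. One $N$ serves for any compact interval of admissible parameters $t$, or of elliptic multiples of a given weight.
\end{thm}

We prove this in Section~\ref{sec:shrink}, by induction on the rank. Here we prepare the inductive step. The argument for intersections in the next lemma follows \cite{CMV}.

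\begin{lem}[local to global]\label{lem:ltg}\leavevmode
\begin{enumerate}[\rm(1)]
\item Let an action on a \cat1 or \cat0 space be modelled at $p$ on a cone on which $u\in G_p$ is a half-turn. If $[x,p]$ is a shortest segment from $x$ to $\Fix(u)$, then $[x,p]\cup u[p,x]$ is a local geodesic.
\item Let an action on a complete \cat0 space be modelled on finitely many good cones. Then {\rm(C2)} and {\rm(C3)} hold, and the pointwise stabiliser of any non-empty set is the stabiliser of a point. Moreover {\rm(C4)} holds, for some $\epsilon$, on any subset that is compact modulo $G$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) If the angle at $p$ were less than $\pi$, then $u$ would fix the bisecting ray. That ray makes an acute angle with $[p,x]$, contradicting the choice of $p$.

(2) Let $g$ fix $p$ and let $g^k$ fix $x$, hence $[p,x]$. Applying (G2) at the last point of $[p,x]$ fixed by $g$ shows that this point is $x$. With (1), this gives (C2). The assertion about (C4) follows by taking a Lebesgue number for the cover by model balls.

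Call a subgroup of $G_x$ parabolic if it is the intersection of $G_x$ with a parabolic subgroup of $A_T$, that is, the stabiliser of a point of the model ball. By (G2) and Theorem~\ref{thm:parab}(1), these subgroups are closed under intersection and their chains have bounded length. Also, for $y$ in the model ball, the parabolic subgroups of $G_y$ are those of $G_x$ that lie in $G_y$.

Given $x'$, choose points $x=x_0,\dots,x_l=x'$ on $[x,x']$ such that, of any two consecutive ones, one lies in the model ball of the other. By descending induction, $G_{x_i}\cap\dots\cap G_{x_l}$ is parabolic in $G_{x_i}$. For $i=0$ this group is $G_x\cap G_{x'}$. So the pointwise stabiliser of any set containing $x$ is parabolic in $G_x$, and the remaining assertions follow.
\end{proof}

\begin{rem}[\v Svarc--Milnor]\label{rem:SM}
Consider an action modelled on cones, an invariant subset that is compact modulo $G$, and a point $o$ in it. There is a set $\Omega\subset G$, the union of a finite set and finitely many point stabilisers, with the following property. If $o$ and $go$ are joined in the subset by a path of length $D$, then $g$ is a product of $O(D+1)$ elements of $\Omega$. Indeed, follow the path through the translates of a fine finite net. For net points $y,y'$, the elements taking $y'$ close to $y$ lie in a single coset of a point stabiliser.
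\end{rem}

\subsection{Complex hyperbolic metrics}
We normalise the complex hyperbolic metric on the unit ball by $\cosh d(x,y)=|1-(x,y)|/\sqrt{(1-|x|^2)(1-|y|^2)}$.

\begin{lem}\label{lem:ball}
Suppose that $C=\C^m\times X_T^\kappa$ is \cat0, with developing map $\zeta\colon C\to\C^n$. For the length metric pulled back by $\zeta$ from the complex hyperbolic metric, small balls about the apex are \cat{-1}.
\end{lem}

\begin{proof}
The map $\zeta$ preserves lengths of paths for both the flat and the hyperbolic metrics, as one checks on each stratum. Scalar multiplication by complex numbers near $1$ lifts to $C$. Using the flat metric, put $\langle x,y\rangle=\frac12(|x|^2+|y|^2-d(x,y)^2)$. As $C$ is a \cat0 cone, $-\langle x,\cdot\rangle$ is convex. For $x,y$ near the apex define
\[
\Phi(x,y)=\max_{|\theta|\le1}\bigl(\cos\theta-\langle x,e^{i\theta}y\rangle\bigr),\qquad
\cosh\delta(x,y)=\frac{\Phi(x,y)}{\sqrt{(1-|x|^2)(1-|y|^2)}}.
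\]
The maximum is attained only for $\theta$ close to $0$.

Let $y$ be a regular point and $\theta$ a maximiser. Develop the geodesic from $e^{i\theta}y$ to $x$ as a straight segment starting at $e^{i\theta}\zeta(y)$, and let $\tilde x\in\C^n$ be its endpoint. Then $|\tilde x|=|x|$, and $\langle x,\cdot\rangle$ has the same $1$-jet at $e^{i\theta}y$ as $\Re(\zeta,\tilde x)$. Since $\theta$ is critical, $e^{i\theta}(1-(\zeta(y),\tilde x))$ is real. So if $\Phi(x,\cdot)$ is differentiable at $y$, it has the same $1$-jet there as $|1-(\zeta,\tilde x)|$. Hence $\delta(x,\cdot)$ is $1$-Lipschitz for the hyperbolic metric.

Now let $y_0,y_1$ be regular, with maximiser $\theta$. Let $\gamma\colon[0,1]\to C$ be the flat geodesic from $y_0$ to $e^{i\theta}y_1$. Put $w(s)=1-s+se^{i\theta}$ and $y_s=\gamma(s)/w(s)$. Varying $\gamma$ by $e^{i\phi(s)}$ shows that $\Im((\zeta\gamma)',\zeta\gamma)$ is constant. Since $\theta$ is critical, the constant is $\sin\theta=\Im(w'\bar w)$. So the lift $(w,\zeta\gamma)$ of $\zeta(y_s)$ to $\C^{1,n}$ is horizontal. Put $q(s)^2=|w|^2-|\gamma|^2$. Then
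\[
q(s)^2=(1-s)^2q(0)^2+2s(1-s)\Phi(y_0,y_1)+s^2q(1)^2,
\]
and the leading coefficient is $|w'|^2-|\gamma'|^2$. Thus $y_s$ has the same hyperbolic speed as the projectivisation of a straight segment in $\R^{1,1}$ with norm $q(s)$, and its length is $\delta(y_0,y_1)$. It follows that $\delta$ is the hyperbolic distance and $y_s$ is a geodesic.

Finally, for every $x$ near the apex, the function
\[
\sqrt{1-|x|^2}\;q(s)\cosh\delta(x,y_s)=\max_{|\phi|\le1/2}\bigl(\Re(e^{i\phi}w(s))-\langle x,e^{i\phi}\gamma(s)\rangle\bigr)
\]
is convex in $s$. In the real hyperbolic plane the corresponding function is affine, so this is the \cat{-1} inequality. It extends to all $y_0,y_1$ by density and completeness.
\end{proof}

\begin{rem}\label{rem:lorentz}
Suppose that in \eqref{eq:split} the form $h$ is Lorentzian, $\nu\ne0$, $e\ne0$, and $h(E,E)<0$ off the mirrors. Letting the $z_j$ tend to $0$ gives $h^0\le0$ on a neighbourhood of $e$. So $h^0(e,e)<0$, and all $c_j$ are positive. The local orbit space of $E$ is the slice $h^0(y,e)=0$. Its complex hyperbolic metric is the one in Lemma~\ref{lem:ball}.
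\end{rem}

\begin{prop}\label{prop:spaces}
Let $S$ be irreducible with $|S|\ge2$, and suppose that all model cones of smaller rank are good.
\begin{enumerate}[\rm(1)]
\item If $S$ is spherical, $\pi_1\PP(M)$ acts cocompactly on a complete \cat{-1} space $Z_S$, and point stabilisers are retracts.
\item If $S$ is not spherical, its Artin complex has a complete invariant \cat0 metric. If $S$ is indefinite, it has a complete invariant \cat{-1} metric.
\end{enumerate}
These actions are modelled on finitely many cones of smaller rank, and $A_S$ satisfies {\rm(G2)}.
\end{prop}

\begin{proof}
(1) Take a constant weight with $\nu<0$ so close to $0$ that it is elliptic on all proper parabolic subgroups. By Theorem~\ref{thm:CHL}, $\PP(M)$ has a complex hyperbolic metric. Let $Z_S$ be the completion of its universal cover. Given $p\ne0$, identify $\PP(M)$ with $M\cap\{\alpha_H=1\}$ for a mirror $H$ missing $p$. Forgetting the mirrors that miss $p$ retracts $\pi_1\PP(M)$ to the local group at $[p]$, which therefore injects. By Remark~\ref{rem:lorentz} and Lemma~\ref{lem:ball}, $Z_S$ is locally \cat{-1} and the action is modelled on Dunkl cones. Loops can be pushed off the singular set, so $Z_S$ is simply connected, hence \cat{-1}.

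(2) The matrix $I-tB$ is the Gram matrix of a Euclidean simplex for $t=t_S$, and of a compact hyperbolic simplex for $t$ slightly larger. Build the Artin complex from this simplex, keeping $t\le1$. Its tangent cones are the $\R^m\times D_T^t$ with $T\subsetneq S$, so the link condition and the Cartan--Hadamard theorem apply.

Property (G2) is Theorem~\ref{thm:parab}(2) in the first case, and follows from Lemma~\ref{lem:ltg}(2) in the second.
\end{proof}

\begin{lem}\label{lem:transl}
Under the same hypotheses, let $\Sigma$ be the link of a model cone of type $S$. There is $\epsilon>0$ such that $d(x,g^kx)\ge\epsilon|k|$ for all $x\in\Sigma$, all $k$, and all $g\in A_S$ without fixed points in $\Sigma$.
\end{lem}

\begin{proof}
It suffices to bound below the stable translation length of $g$. By Remark~\ref{rem:SM}, it suffices to bound its stable length with respect to the corresponding set $\Omega$. Let $Z$ be the space of Proposition~\ref{prop:spaces}. The elements of $\Omega$ move a base point of $Z$ by a bounded amount. Non-elliptic elements have stable translation length bounded below on $Z$, by (C4). This settles the non-spherical case.

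In the spherical case, we work in $\pi_1M=\pi_1\PP(M)\times\langle c\rangle$ and replace $g$ by $g^{|W|}$, which has no fixed point by (G2). The only remaining case is that $g$ is elliptic on $Z_S$. Then $g=c^ju$, where $u$ fixes a point of $\Sigma$ and $j\ne0$. So it is enough to show that the central element $c$ has positive stable length.

Let $\zeta$ be the Lorentzian developing map defining $Z_S$. For a negative vector $v$, let $\Theta_v$ be a continuous branch of $\arg h(\zeta,v)$ on $\widetilde M$. The ratio $h(\zeta,v)/h(\zeta,v')$ lies in a disc missing $0$, so $\Theta_v-\Theta_{v'}$ varies by at most $\pi$. The local group at $p$ preserves $\Theta_v$ when $v$ is the limit of $\zeta$ at $p$, since $h(\zeta,v)$ is then holomorphic and non-zero near $p$. Hence $|\Theta_v(\omega o)-\Theta_v(o)|$ is bounded over all $\omega\in\Omega$ and all $v$. It follows that $|\Theta_v(fo)-\Theta_v(o)|$ is at most a constant times the $\Omega$-length of $f$. For $f=c^j$ it equals $2\pi|j\nu|$.
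\end{proof}

\section{Shrinking the links}\label{sec:shrink}

In this section $S$ is irreducible with $|S|\ge2$, and $\Sigma$ is the link of a model cone of type $S$, with its length metric $d_0$.

\begin{defi}
A \emph{shrinking} of $\Sigma$ consists of invariant metrics $d_s$ and a homotopy of equivariant maps $f_s\colon\Sigma\to\Sigma$, for $s$ in an interval starting at $0$, such that:
\begin{itemize}
\item each $(\Sigma,d_s)$ is the link of a model cone, and $d_s$ is continuous in $s$ for the bi-Lipschitz topology;
\item $f_0$ is the identity and $f_s\colon(\Sigma,d_0)\to(\Sigma,d_s)$ is $1$-Lipschitz.
\end{itemize}
It is \emph{total} if $\Sigma$ is simply connected and the Lipschitz constant of $f_s$ tends to $0$.
\end{defi}

\subsection{Real cones}

\begin{prop}\label{prop:real}
Increasing $t$ gives a shrinking of the link of $D_S^t$. It ends at the link of $D_S^1$ if $S$ is spherical, and is total otherwise.
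\end{prop}

\begin{proof}
Let $t'>t$ be close to $t$. The matrix $U=(t'-t)B(I-tB)^{-1}$ has non-negative entries, so the binomial series $J=\sqrt{I-U}$ has non-positive off-diagonal entries. The vectors $n_i'=\sum_jJ_{ij}n_j$ have Gram matrix $I-t'B$, and so define a copy of $K^{t'}$.

For $x\in K^t$, the nearest point of $K^{t'}$ is $p=x+\sum\lambda_jn_j'$, with $\lambda_j\ge0$ and $\lambda_j(n_j',p)=0$. Suppose that $(n_i,x)=0$. Then either $\lambda_i>0$, or $(n_i',p)\le(n_i',x)\le0$. In both cases $(n_i',p)=0$, so $x\mapsto p$ preserves closed faces. This map is $1$-Lipschitz, and $|p|^2=|x|^2-|x-p|^2$ with $|x-p|=O(t'-t)|x|$. It therefore induces a $(1+O((t'-t)^2))$-Lipschitz map of spherical simplices, within $O(t'-t)$ of the projective linear identification.

Compose these maps over finer and finer subdivisions of the parameter interval. By the Arzel\`a--Ascoli theorem we obtain a homotopy of face-preserving $1$-Lipschitz maps, which extends equivariantly to $\Sigma$.

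If $t_S\le1$, then $(I-tB)^{-1}$ has a simple pole at $t_S$ along the positive eigenvector. So the Riemannian metric of the simplex is $(t_S-t)\hat g_t$, with $\hat g_t$ smooth and positive definite up to $t=t_S$. Beyond some $t_1<t_S$ it decreases to $0$, and we keep the map $f$ constant from $t_1$ on.
\end{proof}

\subsection{Dunkl cones}
Let $0<\nu<1$. For $X\in V$, write $\rho_{XX}=\partial_w^2\rho(z+wX)|_{w=0}$ and $|X|^2=h(X,X)=\rho_{X\bar X}$.

\begin{lem}\label{lem:ineq}
At every point of $M$ we have $|\rho_{XX}|\le\frac a\nu|X|^2$.
\end{lem}

In rank one, where $\rho=|z|^{2\nu}$, this holds with equality. We show that along a line the general case is a superposition of that one.

\begin{proof}
By continuity we may take $z,X$ generic, so that $X\in M$ and the line $z+wX$ meets the mirrors at distinct points $w_H$. On this line let $\lambda=\rho_{w\bar w}=|\zeta'|^2$. By \eqref{eq:split}, near $w_H$ this is a smooth function plus a smooth multiple of $|w-w_H|^{-2\kappa_H}$. By homogeneity, $\lambda$ and $\rho_{ww}$ are $O(|w|^{-2a})$ at infinity.

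\emph{Step 1.} We show that for $s\notin\{w_H\}$,
\begin{equation}\label{eq:frac}
\mu(s):=\lim_{r\to0}\int_{|w-s|>r}\frac{\lambda(s)-\lambda(w)}{|w-s|^{2+2\nu}}\,dA(w)\ge0.
\end{equation}
The form $\omega=(w-s)^{-1-\nu}\zeta'(w)\,dw$ takes values in a flat unitary bundle on $\C\smallsetminus\{s,w_H\}$, and is square-integrable away from $s$. Near $s$ we have $\omega=df$ with $f=\sum_{j\ge0}f_j(w-s)^{j-\nu}$. Let $\chi$ be a cut-off function at $s$ and put $\omega_0=\omega-d(\chi f)$, a closed $L^2$ form. For small $r$, Stokes' theorem gives
\[
\frac i2\int_{|w-s|>r}\omega\wedge\bar\omega=\frac i2\int\omega_0\wedge\bar\omega_0-\pi\sum_j(j-\nu)|f_j|^2r^{2j-2\nu}.
\]
As $\nu^2|f_0|^2=\lambda(s)$, we get $\mu(s)=-\frac i2\int\omega_0\wedge\bar\omega_0$.

Subtract from $\omega_0$ its orthogonal projection to the $L^2$ closure of $dC_c^\infty$. This does not change the last integral, and leaves a harmonic form $\eta'+\eta''$, with $\eta'$ holomorphic and $\eta''$ antiholomorphic. Thus $\mu(s)=\|\eta''\|^2-\|\eta'\|^2$.

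Write $\eta'=(w-s)^{-1-\nu}d\zeta(Y)\,dw$, where $Y$ is a single-valued holomorphic $V$-valued function. Then $\int|w-s|^{-2-2\nu}h(Y,Y)\,dA<\infty$. Near $w_H$ the form $h$ dominates a multiple of the standard metric, so $Y$ extends over $w_H$. At $s$, integrability forces $Y$ to extend and to vanish. At infinity $h$ is comparable to $|w|^{2\nu-2}$ times the standard metric, so $Y$ is bounded. Hence $Y=0$, which proves \eqref{eq:frac}.

\emph{Step 2.} Up to a positive constant, $\mu$ is the fractional Laplacian $(-\Delta)^\nu\lambda$. Since $\kappa_H<a$, the order $2\kappa_H+2\nu$ of its singularity at $w_H$ is less than $2$. So $(-\Delta)^\nu\lambda$ is locally integrable, and is non-negative as a distribution. Since $\lambda\ge0$ vanishes at infinity, the Riesz representation theorem \cite[Chapter~I, \S6]{Lan} gives a positive measure $m$ with $\lambda(w)=\int|w-s|^{-2a}\,dm(s)$. Put
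\[
b(w)=-\frac a\nu\int\frac{\overline{w-s}}{w-s}\,|w-s|^{-2a}\,dm(s).
\]
The kernels of $\lambda$ and $b$ are $\nu^{-2}\partial\bar\partial|w|^{2\nu}$ and $\nu^{-2}\partial^2|w|^{2\nu}$, so $\bar\partial b=\partial\lambda=\bar\partial\rho_{ww}$ as distributions. Also $|b|\le\frac a\nu\lambda$. So $b-\rho_{ww}$ is entire and vanishes at infinity, whence $\rho_{ww}=b$.
\end{proof}

We now let the weight vary along a ray, parametrised by $\nu$.

\begin{lem}\label{lem:small}
There is $C$ such that $|\rho_{XX}|\le C|X|^2$ for all small $\nu>0$ and all $X$ with $h(X,E)=0$.
\end{lem}

\begin{proof}
By homogeneity and compactness, it suffices to work near a point $p\ne0$, in the coordinates of \eqref{eq:split}. These are analytic in $\nu$ near $0$, where all $\nu_j$ are positive. Let $\|\cdot\|$ be the norm of the flat metric $|dy|^2+\sum h_j$. By Theorem~\ref{thm:CHL}(2), at $\nu=0$ we have $c_j>0$ and $\ker h^0=\C p$. Hence $h^0(\cdot,p)=O(\nu)$, and $\partial\rho=h(\cdot,E)/\nu$ is uniformly bounded for $\|\cdot\|$.

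The trivial connections of the old and the new coordinates differ by a holomorphic $W_p$-invariant tensor $F$, and
\[
\rho_{XX}=\sum_jc_j(\rho_j)_{X_jX_j}+\partial\rho(F(X,X)).
\]
The function $\|F\|$ is plurisubharmonic off the mirrors. It is bounded near a generic point of a mirror $x=0$: there the metric has the form $|dy|^2+|x|^{-2\kappa_H}|dx|^2$, and the coefficients of $dy\,dy\otimes\partial_x$ are odd in $x$. Apply the maximum principle on generic parallel discs whose boundaries lie in a compact set missing the mirrors. This bounds $\|F\|$ near $p$, uniformly in $\nu$. With Lemma~\ref{lem:ineq} for the $V_j$, we obtain $\rho_{XX}=O(\|X\|^2)$.

It remains to compare the two norms. Since $\partial\rho$ is bounded, $\partial\rho(E)=\nu\rho$ converges to a constant as $\nu\to0$, locally uniformly on $V\smallsetminus0$. If this constant were $0$, then by \eqref{eq:split} the function $\rho$ would converge to a continuous scale-invariant potential for $h_0$. This would be a plurisubharmonic function on $\PP(V)$, so $h_0=0$, which is false. Thus $\ker\partial\rho$ is uniformly transverse to $E=p+O(\nu)$. On it, $\|X\|=O(|X|)$ for small $\nu$.
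\end{proof}

The flow in the next proof is that of Moser's trick \cite{Mos}, corrected by a dilation.

\begin{prop}\label{prop:dunkl}
The link of a Dunkl cone has a total shrinking, obtained by scaling up the weight until $\nu$ tends to $0$. For $\kappa=0$ one uses the constant weights.
\end{prop}

\begin{proof}
Let $g=\Re h$, denote $\partial_\nu$ by a dot, and put
\[
v=\dot\rho,\qquad\xi=-\tfrac14\operatorname{grad}_g(v-\rho/\nu).
\]
Differentiating $E\rho=\nu\rho$ gives $Ev=\nu v+\rho$. Since $\operatorname{grad}\rho=\frac2\nu(E+\bar E)$, it follows that $\dot\rho+\xi\rho=0$.

Write $\nabla=d+\Gamma$, so that $\dot\Gamma=-\Gamma/a$. Differentiating $\rho_{XX}=\partial\rho(\Gamma(X)X)$ shows that the $(2,0)$-part of the covariant Hessian of $v$ is $-\rho_{XX}/a$. Its $(1,1)$-part is $\dot h$. Therefore
\begin{equation}\label{eq:flow}
(\dot g+L_\xi g)(X,X)=\frac1\nu|X|^2+\frac1a\Re\rho_{XX}\in\Bigl[0,\ \frac2\nu|X|^2\Bigr],
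\end{equation}
by Lemma~\ref{lem:ineq}. The bounds persist at $\nu=1$ by continuity.

We check that trajectories of $\partial_\nu+\xi$ do not reach the mirrors for $\nu\in(0,1]$. Let $\delta(\nu)$ be the distance from a trajectory $z(\nu)$ to the mirrors. At a given time it is realised by a segment ending at some $p\in V$. In the coordinates \eqref{eq:split} at $p$, let $r=(\sum c_j\rho_j)^{1/2}$ be the distance to the stratum of $p$. Near $p$, the segment is $y=0$, $z_j=r^{1/\nu_j}u_j$ with $u_j$ regular.

We claim that $(\partial_\nu+\xi)r\to0$ along the segment. If $p=0$, then $r^2=\rho$ is conserved. Otherwise $\rho=\rho^0(y)+r^2$. By equivariance of the coordinates, $\dot z_j=O(|z_j|)$, and $\partial_\nu(\rho^0(y))$ is a smooth function with no linear term in the $z_j$. By homogeneity of $\rho_j$ and since $\nu_j\le1$, both $\dot r$ and $\xi r=-\frac14\partial_r(v-\rho/\nu)$ are $O(r|\log r|)$ along the segment. This proves the claim.

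Cut the segment close to $p$, transport the long part by the flow, and use $r$ to bound the distance from the cut point to the mirrors. By \eqref{eq:flow},
\[
\limsup_{\nu'\to\nu}\frac{\delta(\nu')-\delta(\nu)}{|\nu'-\nu|}\le\frac{\delta(\nu)}\nu .
\]
Since $\delta$ is also lower semicontinuous, $|\log\delta(\nu')-\log\delta(\nu)|\le|\log\nu'-\log\nu|$. So the flow exists on $(0,1]$.

The flow identifies the level sets $\rho=1$ by $W$-equivariant bi-Lipschitz maps, which do not increase lengths as $\nu$ decreases. These maps lift to the universal covers and extend to their completions, which are simply connected. Use them to identify the links, and let $f_s$ be the identity.

A tangent vector to $\rho=1$ has the form $X=X'+icE$, with $h(X',E)=0$ and $c\in\R$. By homogeneity, $\rho_{XX}=\rho_{X'X'}+c^2a\nu\rho$. By Lemma~\ref{lem:small}, the expression \eqref{eq:flow} is at least $|X|^2/2\nu$ for small $\nu$. So the Lipschitz constant is $O(\nu^{1/4})$, and the shrinking is total.
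\end{proof}

\subsection{Proof of Theorem~\ref{thm:good}}
The first part of the next lemma adapts Bowditch's method of short homotopies \cite{Bow}.

\begin{lem}\label{lem:back}
Consider a shrinking in which every $d_s$ is locally \cat1.
\begin{enumerate}[\rm(1)]
\item If it is total, or some $d_s$ is \cat1, then $d_0$ is \cat1.
\item Suppose that every $d_s$ is \cat1, and that $u\in A_S$ is a half-turn on the model cone at each of its fixed points, for every $s$. If the shrinking is total and $\Fix(u)\ne\varnothing$, or if $u$ is a half-turn for some $d_s$, then $u$ is a half-turn for $d_0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Call a path \emph{short} if its length is less than $\pi$. In a complete locally \cat1 space, a short local geodesic minimises length among nearby paths. It can be continued uniquely as its endpoints move, for as long as its length stays bounded away from $\pi$; see \cite{AB} and \cite[Chapter~9]{AKP}.

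Given a short path $c$, continue the constant geodesic at $c(0)$ by moving one endpoint along $c$. This gives a local geodesic $\sigma(c)$, homotopic to $c$ through paths no longer than $c$. By uniqueness of continuation, $\sigma$ is continuous along homotopies of short paths, and is constant along those that fix the endpoints.

Let $c_0,c_1$ be paths with the same endpoints and of $d_0$-length at most $\ell<\pi$. Let $I$ be the set of $s$ with $\sigma_s(f_sc_0)=\sigma_s(f_sc_1)$. It is non-empty. This is clear if some $d_s$ is \cat1. In the total case, choose a homotopy from $c_0$ to $c_1$ through paths of bounded length; its image under $f_s$ eventually consists of short paths.

Let $s\in I$, and let $s'$ be so close to $s$ that the intervening metrics are pairwise bi-Lipschitz with constant less than $\pi/\ell$. The paths $f_sc_i$ are homotopic through paths of $d_s$-length at most $\ell$, which are $d_{s'}$-short. So $\sigma_{s'}(f_sc_0)=\sigma_{s'}(f_sc_1)$. The two families $r\mapsto\sigma_{s'}(f_rc_i)$ have the same endpoints and agree at $r=s$, so they agree at $r=s'$. Thus $I$ is open and closed, and $0\in I$.

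Hence short local $d_0$-geodesics are minimising, are determined by their endpoints, and vary continuously with them. By Alexandrov's patchwork \cite[II.4.9]{BH}, $d_0$ is \cat1.

(2) Let $\ell=d_0(x,ux)<\pi$ and $\phi(s)=d_s(f_sx,\Fix(u))$. If $\phi(s)<\pi/2$, there is a nearest fixed point, and Lemma~\ref{lem:ltg}(1) gives $2\phi(s)=d_s(f_sx,uf_sx)\le\ell$. So the continuous function $\phi$ takes no value in $(\ell/2,\pi/2)$. By hypothesis it takes a value below $\pi/2$. Hence $\phi(0)\le\ell/2$, and the midpoint of $[x,ux]$ is fixed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:good}]
We use induction on $|S|$. Products of good cones are good. In rank one, a real cone is an infinite star, and a Dunkl cone is the cone over a line which the generator translates by $\pi\nu$. Both are good. So let $S$ be irreducible with $|S|\ge2$. Property (G2) holds by Proposition~\ref{prop:spaces}, and all links are locally \cat1 by induction.

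Along each of our shrinkings, the parameters of the cones of smaller rank stay in compact admissible intervals, since proper subtypes are still non-degenerate at $\nu=0$ and at $t=t_S$. So one $N$ serves for all these cones.

Suppose that the shrinking is total. Then every $d_s$ is \cat1, by Lemma~\ref{lem:back}(1) applied with $d_s$ as initial metric. Lemma~\ref{lem:back}(2) gives (G3) for elements with a fixed point in $\Sigma$, and Lemma~\ref{lem:transl} gives it for the others. The resulting $N$ is locally uniform in the parameter, by bi-Lipschitz continuity.

There remain the real cones of spherical type. The preimage of the real points of $V$ in $X_S^0$ is $D_S^1$; compare \cite{All}. The maps $x+iy\mapsto x+isy$, for $0<s\le1$, preserve $M$ and are $1$-Lipschitz. As $s\to0$, their lifts converge to a $1$-Lipschitz retraction $X_S^0\to D_S^1$. So $D_S^1$ is a convex invariant subspace of a good cone, and is good. For $t<1$, apply Proposition~\ref{prop:real} and Lemma~\ref{lem:back}.
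\end{proof}

\section{Affine Artin groups}\label{sec:affine}

\subsection{The toric structure}
Consider a root system of type $D_n$ ($n\ge4$) or $E_n$, with Weyl group $W$ and $(\alpha,\alpha)=2$. Let $\TT$ be the complex torus whose character lattice is the root lattice, and $\mathfrak h$ its Lie algebra. Let $\TT^\circ$ be the complement of the mirrors $e^\alpha=1$. Then $G=\pi_1\TT^\circ$ is commensurable with the Artin group of type $\widetilde D_n$ or $\widetilde E_n$ \cite{vdL}.

Let $\beta$ be the simple root at the branch node, $\omega$ its fundamental weight, and $m_\alpha=(\alpha,\omega)$. We have $(\omega,\omega)=n-2,6,12,30$ in types $D_n,E_6,E_7,E_8$.

\begin{thm}[\cite{HL}]
For small $k>0$, the identity of quadratic forms on $\mathfrak h$
\begin{equation}\label{eq:HL}
d^2f+\frac k2\sum_{\alpha>0}\frac{1+e^{-\alpha}}{1-e^{-\alpha}}(\partial_\alpha f)\,\alpha^2+k^2(\omega,\omega)f\,(\cdot,\cdot)=0
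\end{equation}
has an $(n+1)$-dimensional space of local solutions $f$. A basis gives homogeneous coordinates for the developing map of a $W$-invariant complex hyperbolic structure on $\TT^\circ$.
\end{thm}

Thus the functions $e^\tau f$ are flat coordinates for a connection on $\C\times\TT^\circ$. It has a parallel Lorentzian form, for which $E=\partial_\tau$ is negative. Let $Z$ be the completion of the universal cover of $\TT^\circ$.

On an arm $\alpha_1,\dots,\alpha_r$ of the diagram, numbered away from $\beta$, put $\ell_j=\alpha_1+\dots+\alpha_j$ and $x_j=e^{-\ell_j}$, with $\ell_0=0$ and $x_0=1$. The function $q=e^{-\beta}$ and the $x_j$, $j\ge1$, of the three arms are coordinates on $\TT$. If $m_\alpha>0$, the coefficients of $\alpha$ do not increase along the arms, so $e^{-\alpha}$ is $q^{m_\alpha}$ times a monomial in the $x_j$. Every $W$-orbit in $\TT$ meets the set $|q|\le1$, $|x_j|\le1$. Let $\theta_j=\partial/\partial\ell_j$ for $j\ge1$, and define $\theta_0$ so that $\partial_{\ell_j-\ell_i}=\theta_j-\theta_i$ for all $i<j$.

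\begin{lem}\label{lem:system}
For $u=e^{k\omega}f$, the system \eqref{eq:HL} reads
\begin{equation}\label{eq:u}
d^2u+k\sum_{\rm arms}\sum_{0\le i<j}(\ell_j-\ell_i)^2\,\frac{x_i\theta_j-x_j\theta_i}{x_i-x_j}u
+k\sum_{m_\alpha>0}\frac{e^{-\alpha}\alpha^2}{1-e^{-\alpha}}(\partial_\alpha-km_\alpha)u=0.
\end{equation}
\end{lem}

\begin{proof}
Let $\mathcal T(\mu)=\frac12\sum_{\alpha>0}(\alpha,\mu)\alpha^2$. For a simple root $\gamma$, pairing the other positive roots by the reflection in $\gamma$ gives $\mathcal T(\gamma)=\gamma\lambda_\gamma$, with $(\lambda_\gamma,\gamma)=2$. Put $c_{\gamma\delta}=(\lambda_\gamma,\delta)$.

Since $\mathcal T$ comes from a symmetric trilinear form, $(\gamma,\delta)\lambda_\gamma+c_{\gamma\delta}\gamma$ is symmetric in the simple roots $\gamma,\delta$. So $c_{\gamma\delta}=0$ if they are orthogonal, and $\lambda_\delta-\lambda_\gamma=c_{\delta\gamma}\delta-c_{\gamma\delta}\gamma$ if they are adjacent. Pairing the last identity with $\gamma$, and with another neighbour $\delta'$ of $\gamma$, gives $c_{\gamma\delta}+c_{\delta\gamma}=1$ and $c_{\gamma\delta}+c_{\gamma\delta'}=0$. As $\beta$ has three neighbours, $\lambda_\beta=2\omega$. By induction along an arm,
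\[
\lambda_{\alpha_j}=2\omega+\sum_{0\le i<j}(\ell_j+\ell_{j-1}-2\ell_i).
\]
It follows that $\mathcal T(\omega)=\omega^2+(\omega,\omega)(\cdot,\cdot)$ and, by telescoping, that
\[
\mathcal T(du)-2\omega\,du=\sum_{\rm arms}\sum_{0\le i<j}(\ell_j-\ell_i)^2\theta_ju.
\]
Now substitute $f=e^{-k\omega}u$ in \eqref{eq:HL}, and use $\frac12\frac{1+e^{-\alpha}}{1-e^{-\alpha}}=\frac12+\frac{e^{-\alpha}}{1-e^{-\alpha}}$. The positive roots with $m_\alpha=0$ are the $\ell_j-\ell_i$, and collecting their terms gives \eqref{eq:u}.
\end{proof}

\begin{lem}\label{lem:toriclocal}
Let $k$ be small and $p=(q,x)\in\C^*\times\C^{n-1}$. Over a neighbourhood of $p$, the space $Z$ is locally \cat{-1} and the action of $G$ is modelled on Dunkl cones from a finite list. The local group at $p$ is a retract of its normaliser in $G$.
\end{lem}

\begin{proof}
For each $x_j$ that vanishes at $p$, put $x_j=z_j^2$, $\partial_j=\partial/\partial z_j$ and $\Delta_j=z_j^{-1}dz_j^2\,\partial_j$. We list the polar terms of \eqref{eq:u} in these coordinates.

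The operator $d^2$ contributes $\Delta_j$ for each $z_j$. A pair $i,j$ on an arm with only $x_j$ vanishing contributes $-2k\Delta_j$. A pair with both coordinates vanishing contributes
\[
2k\frac{(z_jdz_i-z_idz_j)^2}{z_i^2-z_j^2}\Bigl(\frac{\partial_i}{z_i}-\frac{\partial_j}{z_j}\Bigr)
=k\sum_\pm\frac{(dz_i\pm dz_j)^2}{z_i\pm z_j}(\partial_i\pm\partial_j)-2k(\Delta_i+\Delta_j).
\]
If $m_\alpha>0$ and $e^{-\alpha}$ vanishes at $p$, then $e^{-\alpha}\alpha^2=4(de^{-\alpha/2})^2$ is holomorphic. The remaining poles come from the subsystem $\Phi_p$ of roots with $e^\alpha$ regular and equal to $1$ at $p$. They have the form required in Lemma~\ref{lem:nf}, with weight $2k$.

Take $\tau-k\omega$ as the extra coordinate. The connection is invariant under the product of $W(\Phi_p)$ and, for each arm, the group of signed permutations of its $m$ variables $z_j$. This product acts holomorphically near the point, and we linearise it. On a factor of type $B_m$ the weights are $2k$ and $1-2kr$, so $a=1-2k(r+1-m)<1$. Hence the weight is positive and elliptic for small $k$. Lemma~\ref{lem:nf}, Remark~\ref{rem:lorentz}, Lemma~\ref{lem:ball} and Theorem~\ref{thm:good} now give the first assertion, provided that the local group injects in $G$.

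Let $\Lambda\le\pi_1\TT$ be the annihilator of $\Phi_p$, and $G'$ its preimage in $G$. The punctured neighbourhood of $p$ lifts to the corresponding cover of $\TT^\circ$. On this cover, the roots in $\Phi_p$, normalised to vanish at $p$, and the vanishing $x_j$ define a map to the complement of the local arrangement. This map retracts $G'$ to the local group, which therefore injects.

Consider the loops of the local group that lift to $\mathfrak h$, and the set of affine mirrors about which some of them wind. For each $\alpha\in\Phi_p$, this set contains exactly one mirror parallel to $\ker\alpha$. It is invariant under the normaliser, which therefore lies in $G'$.
\end{proof}

\subsection{Cusps}

\begin{prop}\label{prop:toric}
The space $Z$ is \cat{-1}, and it has a family of cusps for which {\rm(C2)--(C5)} hold. Each cusp stabiliser is isomorphic to $\Z\times\prod\pi_1\PP(M_{A_{r+1}})$, the product being over the three arms.
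\end{prop}

\begin{proof}
Put $\|q\|=\max_{m_\alpha=1}|e^{-\alpha}|$. This function is invariant under the Weyl group $W'$ of the arms, and equals $|q|$ where all $|x_j|\le1$. The set $\|q\|<1$ lies over the open star of $\omega$ in the Coxeter complex. So its translates under $W/W'$ are disjoint, and it meets only the mirrors of the arms.

Its intersection with $\TT^\circ$ is a punctured-disc bundle over $\prod\PP(M_{A_{r+1}})$, where $M_{A_{r+1}}$ is the set of tuples $(x_0,\dots,x_r)$ of distinct non-zero numbers. The fundamental group of this bundle is $Q=\langle c\rangle\times\prod\pi_1\PP(M_{A_{r+1}})$, where $c$ is the loop about $q=0$. Forgetting the other mirrors retracts $G$ to $Q$. Let $R\subset Z$ be the closure of the $Q$-invariant lift of $\{\|q\|\le1/2\}$. By Lemma~\ref{lem:toriclocal}, the part of $R$ where $\|q\|\ge s>0$ is compact modulo $Q$.

By the Schwarz lemma on the punctured discs, $d(x,cx)\to0$ uniformly in $R$ as $\|q\|\to0$. By \eqref{eq:u}, along such a disc $q\partial_q(du)=O(q)$. So the residue at $q=0$ of the system for $(u,du)$ is nilpotent of rank one, and the holonomy of $c$ is $v\mapsto v\pm i\,h(v,e)e$ for a null vector $e$. If $\delta(x)$ is the displacement of this holonomy at the developed image $[v]$ of $x$, then
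\[
\sinh\delta(x)=|h(v,e)|^2/|h(v,v)|.
\]
Thus $\log\sinh\delta$ is the pull-back of twice a Busemann function. It is $Q$-invariant and $2$-Lipschitz on $Z$, and $0<\delta(x)\le d(x,cx)$.

It follows that the distance to the frontier of $R$ tends to infinity as $\|q\|\to0$. Hence every point of $Z$ is, up to the action of $W$, covered by Lemma~\ref{lem:toriclocal}. So $Z$ is \cat{-1}, and (C2) and (C3) hold by Lemma~\ref{lem:ltg}.

The displacement of $c$ is bounded below on the $1$-neighbourhood of the frontier of $R$. So for small $\eta>0$, the convex set $Y=\{x:d(x,cx)\le\eta\}$ lies in $R$, at distance at least $1$ from its frontier. It contains all points of $R$ with $\|q\|$ small, and its stabiliser is $Q$. We take as cusps the images of $Y$ under all lifts of elements of $W$. Their complement is relatively compact modulo $G$, which gives (C4). No element of $Q$ is loxodromic, since otherwise the parabolic isometry $c$ would preserve its axis.

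It remains to prove the last part of (C5). The group $Q$ acts cocompactly on $Z'=\prod Z_{A_{r+1}}$. By the bundle description, the point stabilisers of this action are the groups $\langle c\rangle\times G_x$ with $x\in Y$. Fix $o\in\partial Y$ and $o'\in Z'$. As $\partial Y$ is compact modulo $Q$, it suffices to bound $|l|$ in terms of $D$ when $g\in Q$ is not elliptic on $Z$ and $d(o,g^lo)\le D$.

The segment $[o,g^lo]$ lies in a subset of $Y$ that is compact modulo $Q$ and depends only on $D$. By Remark~\ref{rem:SM}, $d(o',g^lo')$ is bounded. If $|l|$ is large, then $g$ is elliptic on each factor of $Z'$ by (C4), and fixes the midpoint of $[o',g^lo']$ by (C2). Hence $u^{-1}gu\in\langle c\rangle\times G_x$, where $x$ belongs to a fixed finite set and $d(o',uo')$ is bounded. By Remark~\ref{rem:SM} for $Z'$, we may multiply $u$ by a power of $c$ so that $d(o,uo)$ is bounded too.

Write $u^{-1}gu\in c^jG_x$. Then $j\ne0$, and $d(x,c^{jl}x)=d(ux,g^lux)$ is bounded. The holonomy of $c$ is parabolic, so this bounds $|l|$.
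\end{proof}

\subsection{The other affine types}
We use Crisp's folding argument \cite{Cri}, which applies now that the Artin complex is known to be \cat0.

\begin{lem}\label{lem:fold}
Every irreducible affine Artin group embeds in an Artin group of spherical type, or of type $\widetilde D_n$ or $\widetilde E_n$.
\end{lem}

\begin{proof}
The group of type $\widetilde A_1$ is free, and for $n\ge2$ that of type $\widetilde A_n$ embeds in type $B_{n+1}$ \cite{KP}. The diagrams $S'=\widetilde B_n,\widetilde C_n,\widetilde F_4,\widetilde G_2$ are the quotients of $S=\widetilde D_{n+1},\widetilde D_{n+2},\widetilde E_6,\widetilde D_4$ by an automorphism $\sigma$ whose orbits consist of commuting generators. Sending an orbit to its product defines a homomorphism $A_{S'}\to A_S$. Identifying the simplex of $S'$ with the $\sigma$-fixed part of the Euclidean simplex of $S$ gives an equivariant map of Artin complexes.

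Let $T\subsetneq S$ be $\sigma$-invariant, with quotient $T'$. As $T$ is spherical, $A_{T'}$ maps isomorphically to $A_T^\sigma$ \cite{Cri}. Moreover, every $\sigma$-invariant coset of a standard parabolic subgroup of $A_T$ has a fixed element. Indeed, after multiplication by a central power of the Garside element, the coset contains positive elements. These are closed under greatest common left divisors, so there is a least one.

Hence our map is locally an isomorphism onto the $\sigma$-fixed set of a tangent cone, which is convex. It is therefore a local isometry to a \cat0 space, and so it is injective. As $A_{S'}$ acts freely on chambers, $A_{S'}\to A_S$ is injective.
\end{proof}

\section{Proof of Theorem~\ref{thm:A} and a question}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Since the uniform alternative passes to direct products and holds for $\Z$, it suffices to treat irreducible $S$ with $|S|\ge2$. By Theorem~\ref{thm:good} and Lemma~\ref{lem:ltg}, the \cat{-1} actions of Proposition~\ref{prop:spaces} satisfy (C2)--(C5) with no cusps. The action of Proposition~\ref{prop:toric} also satisfies (C2)--(C5).

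In each of these actions, consider the stabiliser of an axis. Translation lengths are bounded below, so it has a subgroup $K\rtimes\Z$ of index at most two, where $K$ is the pointwise stabiliser of the axis. By Lemma~\ref{lem:ltg}, $K$ is the stabiliser of a point. In the spherical and toric cases $K$ is a retract of its normaliser, so $K\rtimes\Z\cong K\times\Z$. In the indefinite case, $K\rtimes\Z$ contains $K\times\Z$ with index at most $|S|!$, by Lemma~\ref{lem:inner}. Thus it suffices to verify (C1) for the stabilisers of points and cusps, which embed in finitely many groups.

For spherical $S$, the point stabilisers in $Z_S$ embed in spherical Artin groups of smaller rank. By induction and Theorem~\ref{thm:B}, $\pi_1\PP(M)$ satisfies the uniform power alternative. So does $\pi_1M\cong\pi_1\PP(M)\times\Z$, and so does its finite-index overgroup $A_S$.

In types $\widetilde D_n$ and $\widetilde E_n$, the stabilisers of points and cusps embed in spherical Artin groups. So Theorem~\ref{thm:B} applies to $\pi_1\TT^\circ$, which is commensurable with $A_S$. Lemma~\ref{lem:fold} then covers all affine types.

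For indefinite $S$, the point stabilisers in the Artin complex are the proper parabolic subgroups. We conclude by induction on $|S|$ and Theorem~\ref{thm:B}.
\end{proof}

Our exponent comes from compactness arguments and depends on the whole Coxeter matrix. In the class treated in \cite[Theorem~C]{HMS}, it can be read off from the labels.

\begin{question}
What is the least uniform exponent of $A_S$? Is it bounded in terms of the exponents of the spherical parabolic subgroups?
\end{question}

\end{document}
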